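\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cyc}{cyc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Generating pairs, equidistribution,\\ and noncongruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A generating pair of a finite group $G$ has a stabilizer in
$\SL_2(\Z)$, whose modular curve parametrizes $G$-covers of punctured
elliptic curves. Chen conjectured that for simple $G$ this stabilizer
is never a congruence subgroup. Chen, Lubotzky and Tiep found
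infinitely many counterexamples, and proved that each finite simple
group has at least one pair with a noncongruence stabilizer.

We prove that Chen's conjecture holds for almost all generating pairs
as $|G| \to \infty$. In fact the stabilizer almost always maps onto
$\SL_2(\Z/N\Z)$ for all $N$ at once, and lies in no proper subgroup of
small index. We derive consequences for modular forms, for Veech groups
of random square-tiled surfaces, and for covers of closed surfaces.

The proofs adapt the Fourier method which Garion and Shalev used for
the commutator map. Here it shows that the elements $xy^k$ are well
distributed with respect to normal subsets of $G$.
\end{abstract}

\section{Introduction}

\subsection{Finite groups}

Let $G$ be a finite group. The Nielsen moves $(x,y) \mapsto (x,yx)$ and
$(x,y) \mapsto (xy,y)$ induce an action of $\SL_2(\Z)$ on the conjugacy
classes of pairs in $G \times G$. They correspond to the matrices
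\[
T = \begin{pmatrix} 1&1\\0&1 \end{pmatrix}, \qquad
L = \begin{pmatrix} 1&0\\1&1 \end{pmatrix}.
\]
Let $\Gamma(x,y)$ be the stabilizer of the class of $(x,y)$, a subgroup
of finite index. When is it a congruence subgroup?

For metabelian $G$ it always is, by a theorem of Chen and Deligne
\cite{CD}. We study the opposite extreme. Call a subgroup of
$\SL_2(\Z)$ \emph{dense} if it maps onto $\SL_2(\Z/N\Z)$ for every $N$,
that is, if no proper congruence subgroup contains it. A dense proper
subgroup of finite index is called \emph{totally noncongruence}
\cite{WS}.

Garion and Shalev \cite{GS} showed that for large simple groups the
action has many orbits. They bounded an $L_2$-distance by means of
Fourier expansion, deduced that the commutator map almost preserves
measure, and combined this with the fact that almost all pairs
generate. We apply their idea to the stabilizers, replacing the
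commutator by the sequence $x, xy, xy^2, \ldots$.

For $g,y \in G$ and $K \ge 1$ put
\[
\theta(g) = \max_{1 \ne \chi \in \Irr(G)} \frac{|\chi(g)|}{\chi(1)},
\qquad
\eta_K(y) = \frac1K \sum_{|t|<K} \theta(y^t).
\]
If $\eta_K(y)$ is small, the sequence rarely avoids a large normal
subset.

\begin{prop}\label{hit}
Let $A$ be a normal subset of a finite group $G$, of density
$\delta>0$. Fix $y \in G$ and a non-empty set
$D \subseteq \{0,\ldots,K-1\}$. For uniformly random $x \in G$ we have
\[
\PP(xy^k \notin A \text{ for all } k \in D)
\le (\delta^{-1}-1)\,\frac{K}{|D|}\,\eta_K(y).
\]
\end{prop}

For a prime $\ell$, an element is \emph{$\ell$-regular} if its order is
prime to $\ell$. Let $\rho_\ell(G)$ be the proportion of such elements
in $G$, and define
\[
\beta(G) = \sum_{\ell} (\rho_\ell(G)^{-1}-1).
\]
Only the prime divisors of $|G|$ contribute to this sum.

\begin{thm}\label{general}
Let $G$ be a finite group, $y \in G$, and $K$ a positive multiple of
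$3$. Then $\Gamma(x,y)$ is dense for all but at most
$6\beta(G)\eta_K(y)|G|$ elements $x \in G$.
\end{thm}

This says nothing unless $G$ is perfect, since otherwise $\theta$ is
identically $1$.

\subsection{Finite simple groups}

Chen \cite{Ch1} conjectured that $\Gamma(x,y)$ is noncongruence
whenever $x,y$ generate a non-abelian simple group. He proved this when
$x$, $y$ and $xy$ have pairwise coprime orders. Chen, Lubotzky and Tiep
\cite{CLT1} disproved the conjecture, using characteristic quotients of
the free group of rank two of the form $\mathrm{PSL}_3(q)$ and
$\mathrm{PSU}_3(q)$. They also conjectured, and then proved in
\cite{CLT2}, that every non-abelian finite simple group has at least
one generating pair for which $\Gamma(x,y)$ is noncongruence. Much more
is known for the groups $\mathrm{PSL}_2(p)$, through their connection
with Markoff surfaces; see \cite{Ch2,Ch3}.

These results leave open whether the conjecture holds for a typical
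pair. For example, the coprimality condition almost never holds in
$A_n$, where almost all elements have even order. Our main theorem
answers this question for all finite simple groups.

\begin{thm}\label{main}
Let $G$ be a finite simple group and $(x,y)$ a uniformly random
generating pair. With probability tending to $1$ as $|G| \to \infty$,
the following hold.

(i) $\Gamma(x,y)$ is totally noncongruence.

(ii) Every proper subgroup of $\SL_2(\Z)$ containing $\Gamma(x,y)$ has
index greater than $(\log|G|)^{1/3}$.

(iii) The stabilizer of the $\Aut(G)$-orbit of $(x,y)$ is also a proper
subgroup, and hence is totally noncongruence.
\end{thm}

By \cite{CLT1}, exceptional pairs occur in arbitrarily large simple
groups, so the theorem cannot hold for all pairs. We do not classify
the exceptions. The proof depends on the Classification of Finite
Simple Groups.

The noncongruence property passes to extensions.

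\begin{cor}\label{ext}
Let $E$ be a $2$-generated finite group with a simple quotient $G$.
The proportion of generating pairs of $E$ whose stabilizer is a
congruence subgroup tends to $0$ as $|G| \to \infty$, uniformly in $E$.
\end{cor}

\subsection{Modular curves and surfaces}

Let $X(x,y)$ be the compact modular curve of $\Gamma(x,y)$. As $(x,y)$
runs over representatives of the orbits of generating pairs, these
curves are the components of the compactified moduli space of elliptic
curves with $G$-structure \cite{Ch1}. Let $\mu(x,y)$ be the index of
$\pm\Gamma(x,y)$ in $\SL_2(\Z)$.

\begin{cor}\label{curves}
Let $G$ be a finite simple group. Almost all generating pairs $(x,y)$
have the following properties.

(i) The genus of $X(x,y)$ is $(1/12+o(1))\mu(x,y)$, and tends to
infinity with $|G|$.

(ii) A modular form of integral weight for $\Gamma(x,y)$, whose Fourier
coefficients at $\infty$ are integers of a number field, is a modular
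form for $\SL_2(\Z)$.

Moreover, almost every element of $G$ is the commutator of a generating
pair with these properties and those of Theorem~\ref{main}. Such pairs
form at least $(1-o(1))\min_{g \in G}|C_G(g)|$ orbits.
\end{cor}

Part (ii) uses the unbounded denominators theorem of Calegari, Dimitrov
and Tang \cite{CDT}. For genus asymptotics in the case of $\SL_2(p)$,
see \cite{Ch2,Ch3}.

A pair generating $A_n$ or $S_n$ defines a square-tiled surface with
$n$ squares. The stabilizer of its $S_n$-class is the Veech group of
this surface \cite{Sch}. Hubert and Leli\`evre \cite{HL} and
Weitze-Schmith\"usen \cite{WS} found noncongruence Veech groups in
genus two. Schlage-Puchta and Weitze-Schmith\"usen \cite{SW}
constructed totally noncongruence ones in every stratum. For a random
surface we determine the \emph{congruence closure}, meaning the
smallest congruence subgroup containing the Veech group.

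\begin{thm}\label{sym}
Let $x,y$ be independent uniformly random elements of $S_n$. With
probability tending to $1$ as $n \to \infty$, the group $\Gamma(x,y)$
is noncongruence, and its congruence closure is the stabilizer of
$(\operatorname{sgn} x,\operatorname{sgn} y)$. In particular, the
probability that it is totally noncongruence tends to $1/4$.
\end{thm}

There is also a version in higher genus. Let $\pi_g$ be the fundamental
group of a closed orientable surface of genus $g$, and $\Aut^+(\pi_g)$
its group of orientation preserving automorphisms.

\begin{thm}\label{surf}
Fix $g \ge 2$ and let $G$ be a finite simple group. For almost all
$\varphi \in \Hom(\pi_g,G)$, the stabilizer of $\varphi$ in
$\Aut^+(\pi_g)$ maps onto $\Sp_{2g}(\Z)$. Hence the conjugacy class of
$\varphi$ has the same orbit under the Torelli group as under the whole
mapping class group.
\end{thm}

\subsection{Notation and layout}

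Simple groups are non-abelian. Random elements are uniform and
independent unless we say otherwise. The term \emph{almost all} and the
symbol $o(1)$ refer to the limit $|G| \to \infty$, and $c,C$ denote
positive absolute constants. We write $|g|$ for the order of $g$,
$\cyc(g)$ for the number of cycles of a permutation, and
$[x,y]=xyx^{-1}y^{-1}$. The Witten zeta function of $G$ is
$\zeta^G(s)=\sum_{\chi \in \Irr(G)}\chi(1)^{-s}$.

Section 2 contains the Fourier argument and proves
Proposition~\ref{hit}. In Section 3 we turn it into information on
stabilizers and prove Theorem~\ref{general}. Section 4 estimates
$\beta$ and $\theta$ for simple groups, and Section 5 proves
Theorem~\ref{main}. The two corollaries are derived in Section 6, and
Theorems~\ref{sym} and~\ref{surf} in Section 7.

\section{Bounding the variance}

To treat $A_n$ and $S_n$ together we work in a slightly wider setting.
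Let $G$ be a normal subgroup of a finite group $H$, with $H/G$ abelian,
and let $\Omega$ be a coset of $G$ in $H$. From now on
\[
\theta(h) = \max \{ |\chi(h)|/\chi(1) : \chi \in \Irr(H),\
G \not\subseteq \ker\chi \} \qquad (h \in H),
\]
and $\eta_K$ is defined using this function. For $H=G$ these are the
functions of the Introduction.

The next lemma is a form of the Plancherel argument of
\cite[Section 2]{GS}. It is also a version for normal subsets of the
mixing inequality of Gowers \cite{Go}.

\begin{lem}\label{mix}
Let $A,A' \subseteq \Omega$ be invariant under conjugation by $H$, with
densities $\delta,\delta'$ in $\Omega$. For $h \in G$ and random
$x \in \Omega$ we have
\[
|\PP(x \in A,\ xh \in A') - \delta\delta'|
\le \theta(h)\sqrt{\delta(1-\delta)\delta'(1-\delta')}.
\]
\end{lem}

\begin{proof}
The functions $f=1_A-\delta 1_\Omega$ and $f'=1_{A'}-\delta'1_\Omega$
are class functions on $H$, with sum zero on each coset of $G$. Their
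Fourier expansions $f=\sum a_\chi\chi$ and $f'=\sum a'_\chi\chi$
therefore involve only characters $\chi$ with
$G \not\subseteq \ker\chi$. Put $m=|H:G|$. The generalized
orthogonality relations give
\[
\frac{\PP(x \in A,\ xh \in A') - \delta\delta'}{m}
= \frac{1}{|H|}\sum_{z \in H} f(z)f'(zh)
= \sum_\chi \overline{a_\chi}\,a'_\chi\,\frac{\chi(h)}{\chi(1)}.
\]
By Plancherel's formula, $\sum|a_\chi|^2=\delta(1-\delta)/m$ and
$\sum|a'_\chi|^2=\delta'(1-\delta')/m$. Now apply the Cauchy--Schwarz
inequality.
\end{proof}

\begin{prop}\label{hit2}
Let $A \subseteq \Omega$ be invariant under conjugation by $H$, of
density $\delta>0$ in $\Omega$. Fix $y \in G$ and a non-empty set
$D \subseteq \{0,\ldots,K-1\}$. For random $x \in \Omega$ we have
\[
\PP(xy^k \notin A \text{ for all } k \in D)
\le (\delta^{-1}-1)\,\frac{K}{|D|}\,\eta_K(y).
\]
\end{prop}

\begin{proof}
Let $Z$ count the $k \in D$ with $xy^k \in A$. Each $xy^k$ is uniform
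in $\Omega$, so $\E Z=\delta|D|$. Lemma~\ref{mix}, applied with
$h=y^{k'-k}$, gives
\[
\operatorname{Var} Z \le \delta(1-\delta)\sum_{k,k' \in D}\theta(y^{k'-k})
\le \delta(1-\delta)\,|D|\,K\eta_K(y).
\]
By Chebyshev's inequality, $\PP(Z=0) \le \operatorname{Var}Z/(\E Z)^2$.
\end{proof}

Proposition~\ref{hit} is the case $H=G$.

\section{Applications of the variance bound}

Let $F_2$ be the free group on $a,b$. Identify a pair $(x,y)$ with the
homomorphism $a \mapsto x$, $b \mapsto y$, and let $\Aut(F_2)$ act by
precomposition. By Nielsen's theorem, the action on $F_2/F_2'=\Z^2$
identifies $\operatorname{Out}(F_2)$ with $\mathrm{GL}_2(\Z)$. This
gives the action described in the Introduction. The matrices $T$ and
$L$ are the images of
\[
\tau:(a,b) \mapsto (a,ba), \qquad \lambda:(a,b) \mapsto (ab,b).
\]
Both automorphisms fix $[a,b]$.

Let $\Gamma_0(x,y)$ be the subgroup of $\SL_2(\Z)$ generated by
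\[
L^kT^{|xy^k|}L^{-k}, \qquad T^kL^{|yx^k|}T^{-k} \qquad (k \in \Z).
\]

\begin{lem}\label{twist}
Every element of $\Gamma_0(x,y)$ is the image of an automorphism of
$F_2$ which fixes $[a,b]$ and the pair $(x,y)$. In particular
$\Gamma_0(x,y) \le \Gamma(x,y)$.
\end{lem}

\begin{proof}
The elements $u=ab^k$ and $b$ form a basis of $F_2$. The automorphism
$\lambda^k\tau^w\lambda^{-k}$ fixes $u$ and sends $b$ to $bu^w$. So it
fixes $(x,y)$ when $w=|xy^k|$. The other generators are treated
symmetrically.
\end{proof}

The following is a special case of the criterion of \cite{SW}, which
works with one prime at a time. We include the proof because it is used
again in Section 7.

\begin{lem}\label{dense}
Suppose that for every prime $\ell$ there are integers
$k \not\equiv k' \pmod\ell$ such that $xy^k$ and $xy^{k'}$ are
$\ell$-regular. Then $\Gamma_0(x,y)$ is dense.
\end{lem}

\begin{proof}
Let $\widehat\Gamma$ be the closure of $\Gamma_0(x,y)$ in
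$\SL_2(\widehat\Z)=\prod_\ell \SL_2(\Z_\ell)$. Fix $\ell,k,k'$ as in
the statement, and put $w=|xy^k|$ and $v=(1,k)$. The matrix
$L^kT^wL^{-k}$ is the transvection $z \mapsto z+w\det(v,z)v$. Hence
$\widehat\Gamma$ contains
\[
z \mapsto z+u\det(v,z)v
\]
for all $u \in w\widehat\Z$. As $w$ is prime to $\ell$, we may take any
$u$ in the factor $\Z_\ell$ of $\widehat\Z$. The resulting elements lie
in the factor $\SL_2(\Z_\ell)$.

The same holds for $v'=(1,k')$, and $v,v'$ is a basis of $\Z_\ell^2$.
In this basis we have obtained all upper and lower unitriangular
matrices, and these generate $\SL_2(\Z_\ell)$. Thus the closed group
$\widehat\Gamma$ contains every factor, and equals
$\SL_2(\widehat\Z)$.
\end{proof}

\begin{lem}\label{index}
Suppose that $\gcd_k|xy^{ek}|=1$ for every integer $1 \le e \le M$, and
that $\gcd_k|yx^k|=1$. Then no proper subgroup of index at most $M$
contains $\Gamma_0(x,y)$.
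\end{lem}

\begin{proof}
Let $\Delta \ge \Gamma_0(x,y)$ have index at most $M$. Then
$L^e \in \Delta$ for some $1 \le e \le M$. Conjugating generators of
$\Gamma_0(x,y)$ by powers of $L^e$, we find that
$T^{|xy^{ek}|} \in \Delta$ for all $k$. Hence $T \in \Delta$.
Conjugating by powers of $T$ now gives $L^{|yx^k|} \in \Delta$ for all
$k$, so $L \in \Delta$. Finally, $T$ and $L$ generate $\SL_2(\Z)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{general}}

We prove that, with $H$ as in Section 2, $y \in G$ fixed and $x \in G$
random,
\begin{equation}\label{e:dense}
\PP(\Gamma_0(x,y) \text{ is not dense}) \le 6\beta(G)\eta_K(y).
\end{equation}
Given a prime $\ell$, divide $\{0,\ldots,K-1\}$ into sets $D_0$ and
$D_1$ according to the parity of the least non-negative residue modulo
$\ell$. Any three consecutive integers have residues of both parities,
so $|D_i| \ge K/3$.

Apply Proposition~\ref{hit2} to each $D_i$, with $A$ the set of
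$\ell$-regular elements of $G$. Outside an event of probability at most
$6(\rho_\ell(G)^{-1}-1)\eta_K(y)$, we find $k \in D_0$ and $k' \in D_1$
with $xy^k,xy^{k'} \in A$. These satisfy $k \not\equiv k' \pmod\ell$.
Summing over $\ell$ and using Lemma~\ref{dense} gives
\eqref{e:dense}. The theorem follows from the case $H=G$ and
Lemma~\ref{twist}. \qed

\medskip

In the same way, taking $D=\{0,\ldots,K-1\}$ and replacing $y$ by
$y^e$, we obtain
\begin{equation}\label{e:gcd}
\PP(\gcd\nolimits_k|xy^{ek}| \ne 1) \le \beta(G)\eta_K(y^e).
\end{equation}

\section{Simple groups: powers of a random element}

Our statements are asymptotic, so we may ignore finitely many simple
groups. If $G=A_n$ we take $H=S_n$, and otherwise we take $H=G$. Put
$\Lambda=\log|G|$.

A simple group of Lie type will be written as
$G=\mathbf G^\sigma/Z(\mathbf G^\sigma)$. Here $\mathbf G$ is a simply
connected simple algebraic group of rank $r$, and $\sigma$ is a
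Steinberg endomorphism. Let $X$ be the weight lattice and $W$ the Weyl
group. Then $\sigma$ acts on $X \otimes \R$ as $q\phi$, where $\phi$ is
an orthogonal map of finite order and $q>1$. For the Suzuki and Ree
groups, $q$ is the square root of the field size. We may assume
$q \ge 2$. Note that $r=O(\Lambda)$ and $\Lambda=O(r^2\log q)$.

We use the following known results.

\begin{thm}\label{known}
Let $G$ be a finite simple group.

(i) For every prime $\ell$ we have $\rho_\ell(G) \ge c/\sqrt n$ if
$G=A_n$, and $\rho_\ell(G) \ge c/r$ if $G$ is of Lie type.

(ii) Fix $0<s \le 1$ and $\epsilon>0$. If $n$ is large and $h \in S_n$
has at most $n^s$ cycles, then $|\chi(h)| \le \chi(1)^{s+\epsilon}$ for
all $\chi \in \Irr(S_n)$.

(iii) If $G$ is of Lie type, its non-trivial irreducible characters
have degree at least $cq^r$.

(iv) Almost all pairs generate $G$, and $\zeta^G(2)=1+o(1)$.
\end{thm}

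Part (i) is due to Babai, P\'alfy and Saxl \cite{BPS}, part (ii) to
Larsen and Shalev \cite[Theorem 1.4]{LaSh}, and part (iii) to Landazuri
and Seitz \cite{LaSe}. For part (iv), see \cite{Di,KL,LiSh1} and
\cite[Theorem 1.1]{LiSh2}.

\begin{lem}\label{beta}
We have $\beta(A_n)=O(\sqrt n\log^2n)$, and $\beta(G)=O(\Lambda^2)$ for
$G$ of Lie type.
\end{lem}

\begin{proof}
The sum $\sum_\ell(1-\rho_\ell(G))$ is the expected number of prime
divisors of $|g|$, for random $g \in G$. It is therefore at most
$\E\log_2|g|=O(\Lambda)$. In $A_n$ we have $|g| \le n^{\cyc(g)}$ and
$\E\cyc(g)=O(\log n)$, so the sum is $O(\log^2n)$. Now divide by
$\min_\ell\rho_\ell(G)$ and use Theorem~\ref{known}(i).
\end{proof}

\begin{lem}\label{altpow}
Let $y$ be random in either coset of $A_n$ in $S_n$. Then
$\E\,\theta(y^t) \le n^{-1+o(1)}$, uniformly for $1 \le t \le n^3$.
\end{lem}

\begin{proof}
At the cost of a factor $2$ we may take $y$ random in $S_n$. The
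expected number of $i$-cycles of $y$ is $1/i$, and each splits into
$\gcd(i,t)$ cycles of $y^t$. By the divisor bound,
\[
\E\cyc(y^t)=\sum_{i \le n}\frac{\gcd(i,t)}{i}
\le \sum_{d \mid t}(1+\log n)=n^{o(1)}.
\]
Fix $\epsilon>0$ with $1/\epsilon$ an integer. Given $h \in S_n$,
choose $s \in \{\epsilon,2\epsilon,\ldots,1\}$ with
$n^{s-\epsilon} \le \cyc(h) \le n^s$. Non-linear irreducible characters
of $S_n$ have degree at least $n-1$. So for large $n$,
Theorem~\ref{known}(ii) yields
\[
\theta(h) \le 2n^{s+\epsilon-1} \le 2n^{2\epsilon-1}\cyc(h),
\]
the first inequality being trivial when $s+\epsilon \ge 1$. Put $h=y^t$
and take expectations. Since $\epsilon$ can be arbitrarily small, the
lemma follows.
\end{proof}

We turn to groups of Lie type. Each $\gamma \in \phi W$ determines a
conjugacy class of $\sigma$-stable maximal tori. The group $S_\gamma$
of rational points of such a torus has character group
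$X/(q\gamma-1)X$; see \cite[Chapter 3]{Ca}. A root $\alpha$ thus maps
$S_\gamma$ onto a cyclic group, whose order $m(\alpha,\gamma)$ is the
order of $\alpha$ in $X/(q\gamma-1)X$.

If $\mathbf G$ is classical and $r \ge 5$, we use the standard
coordinates in $\R^N$, where $N=r+1$ in type $A$ and $N=r$ otherwise.
Each root has one or two non-zero coordinates. These have absolute
value at most $2$, and equal to $1$ if there are two of them. Any two
coordinates of a weight differ by an integer. The map $\gamma$ is a
signed permutation, and when $\gamma$ is random the underlying
permutation is uniform in $S_N$.

\begin{lem}\label{roots}
Let $\alpha$ be a root and $\gamma \in \phi W$.

(i) We have $m(\alpha,\gamma) \ge (q-1)/4$.

(ii) Let $\mathbf G$ be classical with $r \ge 5$. If $\alpha$ has a
non-zero coordinate in a cycle of $\gamma$ of length $d \ge 4$, then
$m(\alpha,\gamma) \ge q^{d/2-4}$.
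\end{lem}

\begin{proof}
Write $m=m(\alpha,\gamma)$, so that $m\alpha=(q\gamma-1)\xi$ with
$0 \ne \xi \in X$.

(i) The weight $\xi$ has a non-zero integer pairing with some coroot.
Root lengths differ by a factor of at most $\sqrt3$, so
$\|\xi\| \ge \|\alpha\|/4$. Also $m\|\alpha\| \ge (q-1)\|\xi\|$, and
(i) follows.

(ii) Label the cycle by $\Z/d\Z$ so that $(\gamma z)_j=\pm z_{j-1}$ for
all vectors $z$. On these coordinates $\gamma^d$ acts as a scalar
$\varepsilon=\pm1$, and
\[
\xi=m(1-\varepsilon q^{-d})^{-1}\sum_{k=1}^d(q\gamma)^{-k}\alpha .
\]
On the cycle, each coordinate of the last sum is either a single
non-zero term or has the form $\pm q^{-k}\pm q^{-k'}$ with $k \ne k'$.
Hence $\xi_j \ne 0$ for every $j$ in the cycle.

There are $h \ge d/2-1$ consecutive positions $i+1,\ldots,i+h$ at which
$\alpha$ vanishes. At each such position $j$ we have
$\xi_j=\pm q\xi_{j-1}$. In particular $\xi_{i+1}-\xi_i$ is a non-zero
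integer, so $|\xi_i| \ge 1/(q+1)$. Therefore
\[
2m \ge \|m\alpha\|_\infty \ge (q-1)\|\xi\|_\infty \ge |\xi_{i+h}|
\ge \frac{q^{d/2-1}}{q+1}.
\]
Since $2(q+1) \le q^3$, this proves (ii).
\end{proof}

\begin{lem}\label{liepow}
Let $G$ be a finite simple group of Lie type. Almost all $y \in G$
satisfy $\theta(y^t) \le Cq^{-r/10}$ for all $1 \le t \le \Lambda^4$.
\end{lem}

\begin{proof}
We may take $y$ random in $\mathbf G^\sigma$. Let $s$ be its semisimple
part. Put $R=\Lambda^4$, and let $\kappa$ be the number of roots
$\alpha$, relative to a maximal torus containing $s$, for which
$\alpha(s)$ has order at most $R$. We claim that $\kappa \le r/10$ with
probability $1-o(1)$.

The conjugacy class of $s$ is distributed like that of a random element
of $S_\gamma$, where $\gamma \in \phi W$ is first chosen at random. We
recall the reason. By Steinberg's theorems \cite[Sections 14--15]{St},
the number of $\sigma$-fixed unipotent elements of $C_{\mathbf G}(s)$
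equals the number of its $\sigma$-stable maximal tori. So $s$ occurs as
a semisimple part once for each $\sigma$-stable maximal torus
containing it. The number of tori in a given class is
$|\mathbf G^\sigma|/|S_\gamma|$ times the proportion of
$\gamma \in \phi W$ which give that class, and the assertion follows.

A cyclic group has at most $R^2$ elements of order at most $R$. Given
$\gamma$, a root $\alpha$ therefore contributes to $\kappa$ with
probability at most $R^2/m(\alpha,\gamma)$. It suffices to prove the
claim along sequences of groups in which $r$ is bounded or
$r \to \infty$.

\medskip

{\bf Case 1.} $r$ is bounded.

Here $q \to \infty$ and $R=O(\log^4q)$. Lemma~\ref{roots}(i) gives
$\E\kappa=O(R^2/q)=o(1)$, so $\kappa=0$ with probability $1-o(1)$.

\medskip

{\bf Case 2.} $r \to \infty$.

Now $\mathbf G$ is classical. Call a coordinate \emph{short} if its
cycle under $\gamma$ has length less than $r^{1/3}$. The expected
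number of short coordinates is at most $r^{1/3}$. So with probability
$1-o(1)$ there are at most $r^{2/5}$ of them, and then at most
$2r^{4/5}$ roots are supported on short coordinates. By
Lemma~\ref{roots}(ii), the expected contribution of all other roots to
$\kappa$ is
\[
O(r^2R^2q^{4-r^{1/3}/2})=O(r^{18}q^{5-r^{1/3}/2})=o(1),
\]
uniformly in $q \ge 2$. This proves the claim.

\medskip

Suppose now that $\kappa \le r/10$ and $1 \le t \le R$. The semisimple
part of $y^t$ is $s^t$. Its centralizer in $\mathbf G$ is connected and
reductive, of dimension at most $r+\kappa \le 1.1r$. By the order
formula for finite reductive groups,
$|C_{\mathbf G^\sigma}(y^t)| \le (q+1)^{1.1r}$. Since
$q+1 \le q^{1.6}$ for $q \ge 2$, column orthogonality gives
\[
|\chi(y^t)| \le (q+1)^{0.55r} \le q^{0.88r}
\]
for every irreducible character $\chi$. Theorem~\ref{known}(iii)
completes the proof.
\end{proof}

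\section{Proof of Theorem \ref{main}}

By Theorem~\ref{known}(iv) we may take $(x,y)$ random in $G \times G$.
Put $M=\Lambda^{1/3}$, and consider the conditions

\medskip
(a) $\Gamma_0(x,y)$ is dense;

(b) $\gcd_k|xy^{ek}|=1$ for all $1 \le e \le M$;

(c) $\gcd_k|yx^k|=1$.
\medskip

\noindent
We show that they hold with probability $1-o(1)$. By symmetry, (c)
fails with the same probability as the case $e=1$ of (b), so we need
only consider (a) and (b). Fix $y$ and a multiple $K$ of $3$. By
\eqref{e:dense} and \eqref{e:gcd}, the proportion of $x$ for which (a)
or (b) fails is at most
\begin{equation}\label{e:fail}
7\beta(G)\sum_{1 \le e \le M}\eta_K(y^e).
\end{equation}

{\bf Case 1.} $G=A_n$.

Take $K=3n$. Lemma~\ref{altpow} gives $\E\,\eta_K(y^e) \le n^{-1+o(1)}$
uniformly for $e \le M$. We have $M=n^{1/3+o(1)}$, and
$\beta(G) \le n^{1/2+o(1)}$ by Lemma~\ref{beta}. So the average of
\eqref{e:fail} over $y$ is at most $n^{-1/6+o(1)}$.

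\medskip

{\bf Case 2.} $G$ is of Lie type.

Take $K=3\lceil\Lambda^3\rceil$, so that $MK \le \Lambda^4$ for large
$G$. By Lemma~\ref{liepow}, almost all $y$ satisfy
$\eta_K(y^e)=O(\Lambda^{-3}+q^{-r/10})$ for all $e \le M$. For these
$y$, Lemma~\ref{beta} shows that \eqref{e:fail} is
\[
O\bigl(\Lambda^{7/3}(\Lambda^{-3}+q^{-r/10})\bigr).
\]
This tends to zero, because $\Lambda=O(\log^2(q^r))$.

\medskip

Now assume that (a)--(c) hold and $y \ne 1$. By Lemma~\ref{twist}, the
group $\Gamma(x,y)$ and all its overgroups are dense.
Lemma~\ref{index} gives part (ii). If $L$ stabilized the
$\Aut(G)$-orbit of $(x,y)$, all the elements $xy^k$ would have the same
order. By (b) this order would be $1$, forcing $y=1$. So the stabilizer
of this orbit is proper. It contains $\Gamma(x,y)$, and parts (i) and
(iii) follow. \qed

\section{Applications to modular curves}

\noindent{\bf Proof of Corollary \ref{ext}}

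By Gasch\"utz's lemma \cite{Ga}, all generating pairs of $G$ have the
same number of lifts to generating pairs of $E$. The stabilizer of a
lift is contained in the stabilizer of its image. Since a subgroup
containing a congruence subgroup is itself congruence, the result
follows from Theorem~\ref{main}(i). \qed

\medskip

\noindent{\bf Proof of Corollary \ref{curves}}

Again we take $(x,y)$ random in $G \times G$.

(i) Let $O$ be the orbit of the class of $(x,y)$, taken modulo the
action of $-I$, which inverts both $x$ and $y$. Then $|O|=\mu$, and the
genus of $X(x,y)$ is
\[
1+\frac{\mu}{12}-\frac{e_2}{4}-\frac{e_3}{3}-\frac{e_\infty}{2}.
\]
Here $e_\infty$ is the number of cycles of $T$ on $O$, while $e_2$ and
$e_3$ count the fixed points on $O$ of the moves
$(x,y) \mapsto (y,x^{-1})$ and $(x,y) \mapsto (y,x^{-1}y)$.
Theorem~\ref{main}(ii) shows that $\mu \to \infty$ for almost all
pairs. By Markov's inequality, it remains to prove that
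$(e_2+e_3+e_\infty)/\mu$ has expectation $o(1)$.

Given $O$, the point defined by $(x,y)$ is uniform in $O$. If one of
the two moves fixes this point, then $y$ is conjugate to $x^{\pm1}$. If
its $T$-cycle has length $w$, then $yx^w$ is conjugate to $y^{\pm1}$.
Let $p_0$ be the probability that $x$ and $y$ are conjugate in $H$. For
fixed $x$, apply Lemma~\ref{mix} with $h=x^w$ to the pairs $(A,A)$ and
$(A,A^{-1})$, and sum over the $H$-classes $A \subseteq G$. This shows
that $yx^w$ is conjugate to $y^{\pm1}$ with probability at most
$2p_0+2\theta(x^w)$. Hence, for every fixed integer $w_0 \ge 1$,
\[
\E\,\frac{e_2+e_3+e_\infty}{\mu}
\le 4p_0+\frac1{w_0}+\sum_{w \le w_0}\bigl(2p_0+2\E\,\theta(x^w)\bigr).
\]
Lemmas~\ref{altpow} and~\ref{liepow} give $\E\,\theta(x^w)=o(1)$ for
each fixed $w$. In particular $\PP(x^w=1)=o(1)$, and so
$p_0 \le 2\E(1/|x|)=o(1)$. As $w_0$ is arbitrary, (i) follows.

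(ii) By \cite{CDT}, a modular form of integral weight for a subgroup of
finite index, whose Fourier coefficients are integers of a number
field, is modular for some congruence subgroup. Together with the dense
group $\Gamma(x,y)$, this subgroup generates $\SL_2(\Z)$.

Finally, \cite[Corollary 1.6]{GS} says that the commutator map sends a
set of density $1-o(1)$ in $G \times G$ onto a set of density $1-o(1)$
in $G$. Apply this to the generating pairs which have all the stated
properties. The conjugacy class of $[x,y]$ is constant on each orbit,
and every class has density at most $1/\min_g|C_G(g)|$. This gives the
bound on the number of orbits. \qed

\section{Symmetric groups and closed surfaces}

For $S_n$ the sign character gives an obstruction at the prime $2$. We
show that, almost always, it is the only one.

\medskip

\noindent{\bf Proof of Theorem \ref{sym}}

When both permutations are even, the result follows from
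Theorem~\ref{main}(iii). Nielsen moves preserve the uniform measure and
permute the other three sign patterns transitively. We may therefore
assume that $x$ is a random odd permutation and $y$ a random even one.
The stabilizer $\Delta$ of this pattern consists of the matrices with
even upper right entry, and has index $3$.

Let $\ell$ be an odd prime, and let $n/2<m \le n-5$ with $m$ even and
prime to $\ell$. Consider the permutations consisting of an $m$-cycle
and an $\ell$-regular even permutation of the remaining points. They
have density $\rho_\ell(A_{n-m})/m$ in the odd coset, and different $m$
give disjoint sets. By Theorem~\ref{known}(i), the $\ell$-regular
elements thus have density $\delta_\ell \ge c/\sqrt n$ in that coset,
for large $n$. As in Lemma~\ref{beta}, it follows that
\[
\sum_{\ell>2}(\delta_\ell^{-1}-1)=O(\sqrt n\log^2n).
\]
Now take $m \equiv 2 \pmod 4$ and a permutation of odd order on the
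remaining points. This shows that the elements of order $2$ modulo $4$
also have density at least $c/\sqrt n$ in the odd coset.

Apply Proposition~\ref{hit2} with $K=3n$, using Lemma~\ref{altpow} and
the sets $D_0,D_1$ of Section 3. With probability $1-o(1)$ we find that

\medskip
(a) the hypothesis of Lemma~\ref{dense} holds for every odd $\ell$;

(b) some $xy^k$ has order $2$ modulo $4$;

(c) some $yx^{2j}$ has odd order.
\medskip

\noindent
For (c), the proposition is applied with $y$ as the random element and
$x^2$ as the fixed one.

Let $\widehat\Gamma$ be the closure of $\Gamma(x,y)$ in
$\SL_2(\widehat\Z)$. By (a) and the proof of Lemma~\ref{dense}, it
contains $\SL_2(\Z_\ell)$ for all odd $\ell$. The vectors $(1,k)$ and
$(2j,1)$ form a basis of $\Z_2^2$. In this basis, (b) and (c) show in
the same way that $\widehat\Gamma$ contains the upper unitriangular
matrices of $\SL_2(\Z_2)$ with even off-diagonal entry, and all the
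lower unitriangular ones.

Any matrix of $\SL_2(\Z_2)$ with even upper right entry can be made
diagonal by multiplying by these elements, without changing its upper
left entry. Applying this to
\[
\begin{pmatrix}1&2u\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\1&1\end{pmatrix}
=\begin{pmatrix}1+2u&2u\\1&1\end{pmatrix} \qquad (u \in \Z_2)
\]
shows that $\widehat\Gamma$ contains all diagonal matrices of
$\SL_2(\Z_2)$. It therefore contains all matrices with even upper right
entry, and has index at most $3$. Since $\Gamma(x,y) \le \Delta$, the
congruence closure is $\Delta$.

If $\Gamma(x,y)$ were a congruence subgroup, it would equal $\Delta$
and contain $L$. All $xy^k$ would then have the same order, which is
$2$ by (a) and (b). But $\PP(x^2=1)=o(1)$. \qed

\medskip

In higher genus, the $L_2$ estimate of \cite{GS} for the commutator map
lets us transfer our result to each handle.

\medskip

\noindent{\bf Proof of Theorem \ref{surf}}

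Write
$\pi_g=\langle a_1,b_1,\ldots,a_g,b_g \mid \prod_i[a_i,b_i]\rangle$.
Let $B$ be the set of pairs $(x,y)$ for which $\Gamma_0(x,y)$ is not
dense. By Section 5 we have $|B|=o(|G|^2)$.

Put $f_j=\sum_{\chi \in \Irr(G)}\chi(1)^{1-2j}\chi$. By Frobenius'
formula, $f_j$ is the density of a product of $j$ random commutators
with respect to the uniform measure. Moreover
$|\Hom(\pi_g,G)|=|G|^{2g-1}\zeta^G(2g-2) \ge |G|^{2g-1}$. For random
$\varphi \in \Hom(\pi_g,G)$ we obtain
\begin{align*}
\PP\bigl((\varphi(a_1),\varphi(b_1)) \in B\bigr)
&\le \frac{1}{|G|^2}\sum_{(x,y) \in B}f_{g-1}([x,y]^{-1})\\
&\le \frac{|B|}{|G|^2}
+\frac1{|G|}\sum_{h \in G}f_1(h)\,|f_{g-1}(h^{-1})-1|\\
&\le \frac{|B|}{|G|^2}+\zeta^G(2)^{1/2}\bigl(\zeta^G(4g-6)-1\bigr)^{1/2}.
\end{align*}
The last step uses Cauchy--Schwarz and the orthogonality relations. As
$4g-6 \ge 2$, the right hand side is $o(1)$ by
Theorem~\ref{known}(iv).

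Let $\Gamma(\varphi)$ be the image in $\Sp_{2g}(\Z)$ of the stabilizer
of $\varphi$, and let $J \cong \SL_2(\Z)$ be the subgroup corresponding
to the first handle. The automorphisms in Lemma~\ref{twist} fix
$[a_1,b_1]$, so they extend to $\pi_g$ by fixing the other generators.
Thus, for almost all $\varphi$, the reduction of $\Gamma(\varphi)$
modulo every $N$ contains that of $J$.

The mapping class group maps onto $\Sp_{2g}(\Z)$ and is generated by
finitely many Dehn twists about non-separating curves \cite{FM}. Hence
finitely many conjugates of $J$, chosen independently of $G$, generate
$\Sp_{2g}(\Z)$. The distribution of $\varphi$ is invariant under
$\Aut^+(\pi_g)$, so the previous conclusion holds for all these
conjugates simultaneously, with probability $1-o(1)$.

In that event $\Gamma(\varphi)$ and $\Sp_{2g}(\Z)$ have the same
reduction modulo every $N$. But $\Gamma(\varphi)$ has finite index, so
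it is a congruence subgroup by \cite{BMS}. It follows that
$\Gamma(\varphi)=\Sp_{2g}(\Z)$. Every mapping class is therefore the
product of one that fixes the class of $\varphi$ and an element of the
Torelli group, which gives the last assertion. \qed

\end{document}
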